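\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Int}{\operatorname{int}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\s}{\mathfrak{s}}
\newcommand{\Z}{\mathbf{Z}}

\title{Knotting arbitrary corks in closed 4-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Akbulut and Yasui proved that a cork of Mazur type has infinitely many embeddings in one closed $4$-manifold whose twists are mutually exotic. We prove this for an arbitrary cork, under a proviso which can fail only if the double or the twisted double of the cork is an exotic $4$-sphere. Our closed $4$-manifolds are not simply connected, and the proof uses no gauge theory. We also show that there is no universal cork for closed $4$-manifolds. Given finitely many corks, we construct infinitely many cork twists of one closed $4$-manifold, no two of which are related by a sequence of twists along the given corks.
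\end{abstract}

\maketitle

\section{Introduction}
Two homeomorphic simply connected closed smooth $4$-manifolds always differ by a cork twist (Curtis--Freedman--Hsiang--Stong~\cite{CFHS}, Matveyev~\cite{M}). It is much less clear what a \emph{given} cork can do. Every cork changes the smooth structure of some $4$-manifold with boundary (Akbulut--Ruberman~\cite{AR}, cf.~\cite{AKMR}). In closed $4$-manifolds, such results have been obtained for special families of corks, for example in \cite{A}, \cite{AY1}, \cite{AKMR} and \cite{G}. Our starting point is the following one.

\begin{theorem}[Akbulut--Yasui {\cite[Theorem 1.2]{AY2}}]\label{th:AY}
For each cork $(C,\tau)$ of Mazur type, some simply connected closed $4$-manifold contains infinitely many copies of $C$ whose cork twists are mutually homeomorphic but not diffeomorphic.
\end{theorem}

Its proof uses the Mazur type condition twice. The Legendrian diagram leads to a symplectic $4$-manifold, and the exchange of dot and zero creates an $S^2\times S^2$ summand. For a general cork we know only that $\tau$ does not extend, and no invariant is guaranteed to see this. As far as we know, it has been open whether such a cork changes the smooth structure of even one closed $4$-manifold.

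In this paper we work directly from the failure of $\tau$ to extend. The strategy is: $(1)$ Embed $C$ in a connected sum of two $4$-manifolds with boundary, so that the twist destroys the separating $3$-sphere; $(2)$ Close up by Davis's reflection group trick, which turns the two boundary components into ends of the universal cover; $(3)$ Let the cork wind $n$ times around an $S^1\times S^3$ summand; $(4)$ Recover $n$ from connected sum decompositions of surgered cyclic covers.

Our corks are contractible $2$-handlebodies, so they include all Stein corks, and $\tau$ need not be an involution. We write $DC$ for the double of $C$, and $D^\tau C$ for the cork twist of $DC$ along $(C,\tau)$. The main theorem (see Section~\ref{sec:knot}) removes the Mazur type condition.

\begin{theorem}\label{th:main}
Let $(C,\tau)$ be any cork which satisfies at least one of the following conditions:
\begin{itemize}
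\item[(a)] $DC$ and $D^\tau C$ are diffeomorphic to $S^4$;
\item[(b)] $\tau$ does not extend to a diffeomorphism $C\#\Sigma\to C\#\Sigma'$ for any homotopy $4$-spheres $\Sigma,\Sigma'$.
\end{itemize}
Then there are connected closed oriented smooth $4$-manifolds $X_n$ $(n\geq 0)$ such that:
\begin{itemize}
\item[(1)] each $X_n$ $(n\geq1)$ is the cork twist of $X_0$ along an embedded copy of $(C,\tau)$;
\item[(2)] the $X_n$ $(n\geq 0)$ are all homeomorphic, and no two are diffeomorphic.
\end{itemize}
\end{theorem}

A cork which violates (a) exhibits an exotic $4$-sphere. Condition (a) holds for corks of Mazur type \cite[Lemma 2.6]{AY2}, and for the simple corks produced by the cork theorem~\cite{MS}. Condition (b) holds whenever $\tau$ moves the Heegaard Floer relative invariant of $C$ (Lemma~\ref{lem:floer}). Section~\ref{sec:remarks} explains why homotopy spheres have to enter the statement.

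If $DC$ is standard and $D^\tau C$ is not, then $(C,\tau)$ is a cork of $S^4$. We thus get the corollary below. It applies to every cork whose $2$-handles homotopically cancel its $1$-handles.

\begin{corollary}\label{cor:effective}
Every cork whose double is diffeomorphic to $S^4$ changes the smooth structure of some closed $4$-manifold.
\end{corollary}

Theorem~\ref{th:AY} was motivated by the question of whether one fixed cork can induce all smooth structures on a $4$-manifold. Yasui~\cite{Y} gave a negative answer when the embedding is fixed. For varying embeddings, Ladu~\cite{L2} showed that the Akbulut cork and its relatives $W_n$ are not universal, and that no cork is universal for $4$-manifolds with boundary. The next theorem (see Section~\ref{sec:universal}) shows that no cork is universal for closed $4$-manifolds. This remains true if we allow repeated twists, and consider only smooth structures which do come from a cork twist.

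\begin{theorem}\label{th:universal}
Let $\Y$ be a finite set of oriented homology $3$-spheres. Then there are a cork $(C,\tau)$ with $\tau^2=\mathrm{id}$ and connected closed oriented smooth $4$-manifolds $X_n$ $(n\geq 0)$ such that:
\begin{itemize}
\item[(1)] each $X_n$ $(n\geq1)$ is the cork twist of $X_0$ along an embedded copy of $(C,\tau)$;
\item[(2)] no two of the $X_n$ $(n\geq0)$ are related by a finite sequence of twists along corks whose boundaries belong to $\Y$.
\end{itemize}
\end{theorem}

Our manifolds have infinite fundamental group. Thus Theorem~\ref{th:main} does not recover the simple connectivity in Theorem~\ref{th:AY}, and Theorem~\ref{th:universal} does not settle the universal cork conjecture of \cite{L2}, which concerns simply connected closed manifolds.

The reflection group trick \cite{D} was first applied to exotic $4$-manifolds by Davis, Hayden, Huang, Ruberman and Sunukjian~\cite{DHHRS}. We borrow their idea of discarding unwanted chambers by embedding them in a ball; compare also \cite[Section 7]{AY2}. Closed $4$-manifolds which are connected sums topologically but not smoothly go back to Kreck--L\"uck--Teichner~\cite{KLT}. Nersisyan~\cite{N} recently obtained examples with two boundary components from links of Mazur manifolds. The use of $U$-torsion in Section~\ref{sec:universal} follows ideas of Morgan--Szab\'o~\cite{MSz} and Ladu~\cite{L1}.

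\section{Corks}\label{sec:cork}
All manifolds are smooth and oriented, and corners are smoothed. Diffeomorphisms and codimension zero embeddings preserve orientations. Connected sums are taken in the interior. When the boundaries of $A$ and $A'$ are identified, $A\cong A'$ means that there is a diffeomorphism respecting this identification.

\begin{definition}
A \emph{cork} is a pair $(C,\tau)$, where $C$ is a compact contractible $4$-manifold built from handles of index at most two, and $\tau$ is a diffeomorphism of $\partial C$ which does not extend to a diffeomorphism of $C$. Let $C^\tau$ denote $C$ with its boundary identified with $\partial C$ via $\tau$, so that $C^\tau\not\cong C$. The \emph{cork twist} of a $4$-manifold along an embedded copy of $C$ replaces that copy by $C^\tau$. In particular $DC=C\cup\overline{C}$ and $D^\tau C=C^\tau\cup \overline{C}$.
\end{definition}

A cork twist preserves the homeomorphism type, by Freedman~\cite{F}. The following notion lets us prove Theorems~\ref{th:main} and~\ref{th:universal} together.

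\begin{definition}
Fix a set $\Y$ of oriented homology $3$-spheres. A \emph{$\Y$-move} removes from the interior of a $4$-manifold a compact contractible codimension zero submanifold whose boundary is diffeomorphic to a member of $\Y$, and glues in any compact contractible $4$-manifold with the same boundary. We write $A\sim A'$ if finitely many $\Y$-moves turn $A$ into a manifold $A''\cong A'$. This is an equivalence relation, and it is just $\cong$ when $\Y$ is empty.
\end{definition}

We will use three standard facts.

\begin{itemize}
\item[(F1)] Homotopic embeddings of a finite graph in a $4$-manifold are isotopic. So a surgery on circles depends only on their free homotopy classes and framings. Surgery on $S^1\times \mathrm{pt}\subset S^1\times S^3$ gives $S^4$ for either framing.\smallskip

\item[(F2)] Let $A\subset \Int X$ be a compact simply connected codimension zero submanifold with connected boundary. Then $\pi_1(X)$ is the quotient of $\pi_1(X-\Int A)$ by the normal closure of $\pi_1(\partial A)$. So circles can be isotoped off $A$, and replacing $A$ by another such manifold does not change $\pi_1(X)$.\smallskip

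\item[(F3)] In a connected noncompact $4$-manifold, take a locally finite family of disjoint compact connected codimension zero submanifolds with connected boundaries. Replacing them by other such manifolds does not change the set of ends. A closed hypersurface which misses them separates the same pairs of ends before and after the replacement.
\end{itemize}

\section{Corks and separating 3-spheres}\label{sec:sphere}
From now on we fix a cork $(C,\tau)$ and put $Y=\partial C$. In this section we carry out step $(1)$ of the strategy.

Choose a handle decomposition of $C$ with one $0$-handle and no handles of index greater than two. It has at least one $2$-handle, since $D^4$ is not a cork \cite{Ce}. Join the belt circles of the $2$-handles in a chain by disjoint arcs in $Y$. Let $R$ be a regular neighborhood in $C$ of the union of these arcs and the cocores of the $2$-handles. Then $R$ is a $4$-ball, and the closure $H$ of $C-R$ is a $1$-handlebody. The intersection $J=R\cap Y$ is a connected $3$-dimensional handlebody which lies in $\partial R$ and contains the belt circles.

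\begin{definition}
Put $E=Y-\Int J$, and define
\[
N=E\times[1,2],\qquad Z=(Y\times[0,3])-\Int N .
\]
Gluing along $Y\times 0$, define
\[
F_1=C\cup (Y\times[0,3]),\qquad K=C\cup Z,\qquad K^\tau=C^\tau\cup Z.
\]
Each of $K$ and $K^\tau$ has two boundary components, namely $Y=Y\times 3$ and $-\partial N$.
\end{definition}

\begin{lemma}\label{lem:K}
$(1)$ $N$ embeds in $S^4$ so that $K\cong F_1\# F_2$, where $F_2=S^4-\Int N$.

$(2)$ $K$, $K^\tau$ and $F_2$ are simply connected.

$(3)$ There is a compact $4$-manifold $N'$ with $\partial N'=\partial N$ such that
\[
K^\tau\cup N\cong C^\tau,\qquad K^\tau\cup N'\cong C\# D^\tau C.
\]
\end{lemma}

\begin{proof}
$(1)$ The manifold $H\cup(E\times[0,2])$ is $H$ with a collar attached along part of its boundary. It is therefore a regular neighborhood of a graph in $\Int F_1$. Since $F_1$ is simply connected, (F1) shows that it lies in the interior of a $4$-ball in $\Int F_1$. This ball contains $N$. Capping off the ball gives an embedding $N\subset S^4$, and $K=F_1-\Int N\cong F_1\#F_2$.

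$(2)$ We have
\[
Z=(Y\times[0,1])\cup (J\times[1,2])\cup(Y\times[2,3]).
\]
By van Kampen's theorem, both $\pi_1(K)$ and $\pi_1(K^\tau)$ are the quotient of $\pi_1(Y)$ by the normal closure of $\pi_1(J)$. Turning $C$ upside down, we see that the belt circles normally generate $\pi_1(Y)$. So this quotient is trivial. The claim for $F_2$ follows from $(1)$.

$(3)$ The first diffeomorphism is clear. Form $\overline{C}\#C$ using a smaller ball concentric with $R$. The two punctured copies of $R$ fit together to give $\partial R\times[1,2]$. This contains $J\times[1,2]$, which meets the two boundary components of $\overline{C}\#C$ exactly in the two copies of $J$. After adding the collars $Y\times[0,1]$ and $Y\times[2,3]$, we obtain an embedding $Z\subset\overline{C}\#C$ which is the identity on $Y\times\{0,3\}$. Let $N'$ be the closure of its complement. Then $K^\tau\cup N'\cong C^\tau\cup(\overline{C}\#C)\cong D^\tau C\#C$.
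\end{proof}

Thus one way of filling the second boundary component remembers the twist, while another way forgets it. A separating $3$-sphere would allow these fillings to differ only by homotopy spheres.

\begin{proposition}\label{prop:split}
Let $\Sigma$ be a homotopy $4$-sphere. Suppose that $K^\tau\#\Sigma\sim Q$, and that a smoothly embedded $3$-sphere separates the two boundary components of $Q$.

$(1)$ There are homotopy $4$-spheres $\Sigma',\Sigma''$ with $C^\tau\#\Sigma'\sim C\#\Sigma''$.

$(2)$ If $\Y$ is empty, then $\Sigma$, $DC$ and $D^\tau C$ cannot all be diffeomorphic to $S^4$.
\end{proposition}

\begin{proof}
Write $Q=Q_1\#Q_2$ with $\partial Q_1=Y$ and $\partial Q_2=-\partial N$. Put $\Sigma_1=Q_2\cup N$ and $\Sigma_2=Q_2\cup N'$. Lemma~\ref{lem:K}.(3) gives
\begin{equation}\label{eq:two}
C^\tau\#\Sigma\sim Q_1\#\Sigma_1,\qquad C\#D^\tau C\#\Sigma\sim Q_1\#\Sigma_2 .
\end{equation}
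Moves preserve homology and fundamental groups, so the right-hand sides are contractible. Hence $\Sigma_1$ and $\Sigma_2$ are homotopy spheres. Now $(1)$ follows from
\[
C^\tau\#\Sigma\#\Sigma_2\sim Q_1\#\Sigma_1\#\Sigma_2\sim C\#D^\tau C\#\Sigma\#\Sigma_1 .
\]

Suppose that $\Y$ is empty and that the three spheres in $(2)$ are standard. Then \eqref{eq:two} reads $C^\tau\cong Q_1\#\Sigma_1$ and $C\cong Q_1\#\Sigma_2$. Glue $\overline{C}$ to both, and put $\Theta=Q_1\cup\overline{C}$. We get $\Theta\#\Sigma_1\cong S^4\cong\Theta\#\Sigma_2$, and so $\Sigma_1\cong\Sigma_1\#\Theta\#\Sigma_2\cong\Sigma_2$. Thus $C^\tau\cong C$, a contradiction.
\end{proof}

We next convert the connected sum into a boundary sum, which is easier to embed.

\begin{definition}
The \emph{dumbbell} is the manifold $P=F_1\cup h\cup F_2$, where $h$ is a $1$-handle joining $\partial F_1$ to $\partial F_2$. We call $F_1$ and $F_2$ its \emph{weights}. Since $\partial K=\partial K^\tau=\partial F_1\sqcup\partial F_2$, we can also attach $h$ to $K$ and to $K^\tau$. Fix a framed circle $\lambda$ in the interior of $Z\cup h$ which runs over $h$ once.
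\end{definition}

By Lemma~\ref{lem:K}, we have $K\cup h\cong P\#(S^1\times S^3)$, and its fundamental group is generated by $\lambda$. So by (F1), surgery on $K\cup h$ along $\lambda$ gives back $P$, relative to the boundary. As $\lambda$ misses $C$, this defines an embedding $C\subset\Int P$. \emph{Twisting a dumbbell} will mean the cork twist along this copy of $C$. The construction gives the following description.

\begin{lemma}\label{lem:surgery}
Let $P_e$ be finitely many disjoint dumbbells in a $4$-manifold $X$. Let $X^\flat$ be obtained from $X$ by replacing the two weights of each $P_e$ with one copy of $K^\tau$. Then the twist of $X$ along all the $P_e$ is obtained from $X^\flat$ by surgery on the corresponding circles $\lambda_e$. \qed
\end{lemma}

Note that $X^\flat$ does not depend on the positions of the $1$-handles.

\section{The reflection group trick}\label{sec:davis}
We recall Davis's construction in the form that we need.

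\begin{theorem}[Davis~\cite{D}, see also {\cite[Section 3]{DHHRS}}]\label{th:davis}
Let $F$ be a compact simply connected $4$-manifold with nonempty connected boundary. Then $\Int F$ embeds in a connected closed oriented $4$-manifold $M$ with the following properties:
\begin{itemize}
\item[(1)] The universal cover $\widetilde M$ is a locally finite union of infinitely many copies of $F$ and $\overline F$ with disjoint interiors, called chambers. Each lift of $\Int F$ is the interior of a chamber;
\item[(2)] The chambers can be ordered so that the union $G_j$ of the first $j$ of them is a codimension zero submanifold, which meets the next chamber in a $3$-ball lying in the boundary of both.
\end{itemize}
\end{theorem}

Here $\widetilde M$ is built by reflecting $F$ under the right-angled Coxeter group of a flag triangulation of $\partial F$, and $M$ is its quotient by the commutator subgroup. Each $G_j$ is a boundary sum of chambers, so $\partial G_j$ and $\widetilde M-\Int G_j$ are connected. Hence $\Gamma=\pi_1(M)$ has one end. In particular $\Gamma$ is infinite, is not cyclic, and is not a nontrivial free product.

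\begin{definition}
Let $M$ be given by Theorem~\ref{th:davis} for $F=F_1\natural F_2$. By shrinking the two summands along collars, we regard $F_1$ and $F_2$ as disjoint submanifolds of $\Int F\subset M$. The corresponding two submanifolds of any chamber are called its \emph{cores}. So each core is a copy of $F_1$, $F_2$, $\overline{F_1}$ or $\overline{F_2}$.
\end{definition}

\begin{lemma}\label{lem:cores}
Let $\Omega$ be a connected sum of finitely many manifolds of the form $G_j$, taken along balls which miss the cores. Then $3$-handles can be attached to $\partial\Omega$ so that the result is the connected sum of all the cores of $\Omega$, where each core is enlarged by a collar and the sums are taken inside these collars.
\end{lemma}

\begin{proof}
Attaching a $3$-handle to a boundary sum $A\natural A'$ along the separating $2$-sphere gives $A\#A'$, with the sum taken in collars of $\partial A$ and $\partial A'$. Apply this inductively to the boundary sums in Theorem~\ref{th:davis}.(2), and then to $F=F_1\natural F_2$. The complement of the cores is connected at every stage, so the positions of the summing balls in it do not matter.
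\end{proof}

\section{Knotted embeddings of a cork}\label{sec:knot}
In this section we construct the manifolds $X_n$ and prove Theorem~\ref{th:main}.

\begin{definition}\label{def:X}
$(1)$ Put $X_0=M\#(S^1\times S^3)$, where the sum is taken away from $F_1\cup F_2$. Fix an arc $\alpha_0$ in the punctured $M$ which joins $\partial F_1$ to $\partial F_2$ outside $\Int(F_1\cup F_2)$, and put the base point on $\alpha_0$. We write
\[
\pi=\pi_1(X_0)=\Gamma*\langle t\rangle,
\]
where $t$ is represented by $S^1\times\mathrm{pt}$.

$(2)$ For $n\geq1$, let $\alpha_n$ be an embedded arc obtained from $\alpha_0$ by inserting, at the base point, a loop which represents $t^n$ and misses $F_1\cup F_2$. Let $P_n\subset X_0$ be a dumbbell consisting of $F_1$, $F_2$ and a thin $1$-handle along $\alpha_n$. Define $X_n$ to be the twist of $X_0$ along $P_n$.
\end{definition}

Each $X_n$ $(n\geq 1)$ is a cork twist of $X_0$ along a copy of $(C,\tau)$. So it is homeomorphic to $X_0$, and we identify $\pi_1(X_n)$ with $\pi$ by (F2).

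\subsection{Surgered cyclic covers}
Fix an integer $m\geq2$. Let $\pi_m$ be the kernel of the homomorphism $\pi\to\Z/m$ which kills $\Gamma$ and sends $t$ to $1$. Let $X_n^{(m)}$ be the corresponding $m$-fold cover of $X_n$.

\begin{definition}
For $n\geq0$ and $g\in\Gamma$, let $V(n,g)$ be a manifold obtained from $X_n^{(m)}$ by surgery on a circle representing $(tg)^m\in\pi_m$. Either framing is allowed.
\end{definition}

\begin{lemma}\label{lem:invariance}
If $X_a\sim X_b$, then $V(a,1)\sim V(b,g)$ for some $g\in\Gamma$ and suitable framings.
\end{lemma}

\begin{proof}
By (F2), the equivalence induces an automorphism $\phi$ of $\pi$, defined up to inner automorphisms. By the Kurosh subgroup theorem, both $\phi$ and $\phi^{-1}$ map $\Gamma$ into a conjugate of $\Gamma$. Distinct conjugates of $\Gamma$ intersect trivially, so we may assume that $\phi(\Gamma)=\Gamma$.

Write $\phi(t)=g_1vg_2$, where $g_1,g_2\in\Gamma$ and $v$ is a reduced word which begins and ends with $t^{\pm1}$. Then $\Gamma$ and $v$ generate $\pi$, and $t$ has exponent sum $\pm1$ in $v$. By cyclically reducing $v$, we see that every nonzero power of $v$ also begins and ends with $t^{\pm1}$, and contains at least as many letters $t^{\pm1}$ as $v$ does. Therefore the same lower bound holds for every element of $\langle\Gamma,v\rangle-\Gamma$. Since $t$ is such an element, $v=t^{\pm1}$. Thus $\phi(t)$ is conjugate to $(tg)^{\pm1}$ for some $g\in\Gamma$.

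It follows that $\phi(\pi_m)=\pi_m$. Since $\pi=\pi_m\langle tg\rangle$, the element $\phi(t^m)$ is conjugate to $(tg)^{\pm m}$ within $\pi_m$. Each move lifts to $m$ disjoint moves in the covers, so $X_a^{(m)}\sim X_b^{(m)}$. Carry a framed circle representing $t^m$ through this sequence, isotoping it off the contractible piece before each move. The same moves then relate the surgered manifolds, and the final circle represents $(tg)^{\pm m}$.
\end{proof}

\begin{lemma}\label{lem:structure}
Put $V_0=M_1\#\cdots\#M_m$, where the $M_i$ $(i\in\Z/m)$ are copies of $M$ and the sums are taken along balls in $\Int F-(F_1\cup F_2)$. Then $V(0,g)\cong V_0$. For $n\geq1$, the manifold $V(n,g)$ is the twist of $V_0$ along $m$ disjoint dumbbells, the $i$-th of which has weights $F_1\subset M_i$ and $F_2\subset M_{i+n}$.
\end{lemma}

\begin{proof}
Let $S=\mathrm{pt}\times S^3\subset X_0$. Choose a circle $\rho\subset X_0$ which represents $tg$, meets $S$ transversely in one point, and misses $F_1$, $F_2$, $\alpha_0$ and $P_n$. Its preimage $\hat\rho$ in $X_0^{(m)}$ is one circle, and it represents $(tg)^m$.

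A regular neighborhood of the union of $\hat\rho$ and the $m$ lifts of $S$ is $S^1\times S^3$ with $m$ balls removed, in which $\hat\rho=S^1\times\mathrm{pt}$. Its complement consists of $m$ copies of $M$, each with a ball disjoint from $F_1\cup F_2$ removed. So surgery on $\hat\rho$ gives $V_0$, after we move these balls within the connected manifold $M-(F_1\cup F_2)$. The lifts of $P_n$ miss $\hat\rho$, and the lift of $\alpha_n$ which starts in $M_i$ ends in $M_{i+n}$. This proves the second claim.
\end{proof}

\begin{lemma}\label{lem:splits}
If $m$ divides $a$, then $V(a,1)$ is a connected sum of $m$ closed manifolds with fundamental group $\Gamma$. Consequently, any two distinct ends of its universal cover are separated by a smoothly embedded $3$-sphere.
\end{lemma}

\begin{proof}
For $a=0$ the first claim is Lemma~\ref{lem:structure}. Let $a>0$. Both weights of the $i$-th dumbbell lie in $M_i$, so $V_0^\flat=M_1^\flat\#\cdots\#M_m^\flat$. The arc of this dumbbell differs from a lift of $\alpha_0$ by a loop representing $t^a$. This loop is null-homotopic in $V_0$, because the surgery kills $t^m$. By (F2), it is a product of conjugates of loops in the boundaries of the weights. So it is also null-homotopic in $V_0^\flat$, as $K^\tau$ is simply connected.

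Hence $\lambda_i$ is homotopic to a circle in $M_i^\flat$ which follows $\alpha_0$ and then passes once through $K^\tau$. By (F1) and Lemma~\ref{lem:surgery}, $V(a,1)$ is the connected sum of the surgeries on the $M_i^\flat$ along these circles. Each summand has fundamental group $\Gamma$.

The universal cover therefore consists of one-ended pieces, glued along $3$-spheres in the pattern of a tree. Given an end, orient each edge of the tree towards it. If all edges point towards one vertex, then the given end is the end of that piece. Otherwise they point along a ray, and the far sides of the spheres on this ray form a neighborhood basis of the end. In both cases the orientations determine the end, which proves the second claim.
\end{proof}

\subsection{Localization of a separating sphere}
We now show that, when $m$ does not divide $b$, such spheres can be transplanted into the manifold of Proposition~\ref{prop:split}.

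\begin{proposition}\label{prop:local}
Suppose that $m$ does not divide $b$ and that $V(b,g)\sim V'$, where any two distinct ends of the universal cover of $V'$ are separated by a smoothly embedded $3$-sphere. Then the hypothesis of Proposition~\ref{prop:split} holds for some $\Sigma$ which is a connected sum of copies of $DC$ and $D^\tau C$.
\end{proposition}

\begin{proof}
Put $V=V(b,g)$. The universal cover $\widetilde V_0$ is a connected sum of copies $\widetilde M_u$ of $\widetilde M$, indexed by the vertices $u$ of a tree. Each $\widetilde M_u$ determines an end $\epsilon_u$, and these ends are distinct. The universal cover $\widetilde V$ is the twist of $\widetilde V_0$ along all lifts of the $m$ dumbbells. Fix one lift $P_*$, and let its weights $F_1$ and $F_2$ lie in $\widetilde M_v$ and $\widetilde M_w$. By Lemma~\ref{lem:structure}, these cover different summands of $V_0$, so $v\neq w$. We use (F3) to regard $\epsilon_v$ and $\epsilon_w$ as ends of all the noncompact manifolds below.\smallskip

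\emph{Step 1. Reduction to finitely many dumbbells.}
Call such a manifold \emph{splittable} if, after finitely many $\Y$-moves, it contains a smooth $3$-sphere separating $\epsilon_v$ from $\epsilon_w$. Suppose that a splittable manifold $W'$ is obtained from $W$ by a locally finite family of replacements as in (F3). The moves and the sphere involve only a compact part of $W'$, and this part meets only finitely many of the replaced pieces. By (F3), making just these finitely many replacements in $W$, or any larger finite set of them, gives a splittable manifold.

A $\Y$-move on a closed manifold lifts to a locally finite family of disjoint $\Y$-moves in the universal cover. The universal cover of $V'$ is splittable. Going backwards along the sequence of moves from $V$ to $V'$, we find that $\widetilde V$ is splittable. Applying the observation once more, we obtain a finite set $\mathcal F$ of lifted dumbbells, containing $P_*$, such that the twist of $\widetilde V_0$ along $\mathcal F$ is splittable.\smallskip

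\emph{Step 2. Reduction to a compact manifold.}
Choose a finite subtree containing $v$ and $w$. For each of its vertices $u$, choose a submanifold $G^u\subset\widetilde M_u$ of the form $G_j$ which contains the summing balls of the adjacent edges of the subtree. Let $\Omega$ be the connected sum of the $G^u$. Apart from finitely many balls, at which other copies of $\widetilde M$ are attached, $\Omega$ is a submanifold of $\widetilde V_0$. We make these choices so large that the interior of this submanifold contains the dumbbells in $\mathcal F$ and, after they are twisted, the compact part involved in the moves and the sphere.

The end $\epsilon_v$ is joined to $\partial G^v$ outside $\Omega$, and likewise for $w$. Hence the twist of $\Omega$ along $\mathcal F$ contains, after finitely many $\Y$-moves, a smooth $3$-sphere separating $\partial G^v$ from $\partial G^w$.

Attach $3$-handles to $\Omega$ as in Lemma~\ref{lem:cores}, and call the result $\Omega^+$. It has one boundary component for each core. The sphere now separates the boundary components which come from $G^v$ from those which come from $G^w$.\smallskip

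\emph{Step 3. Identification of the twisted manifold.}
The manifold $\Omega^+$ is a connected sum of collared cores, and it is simply connected. The weights of the dumbbells $P_e\in\mathcal F$ are among these cores. Replacing the two weights of $P_e$ by $K^\tau$ turns their two summands into $K^\tau\#(S^1\times S^3)$. Thus
\[
(\Omega^+)^\flat\cong \Big(\mathop{\#}_{P_e\in\mathcal F}\big(K^\tau\#(S^1\times S^3)\big)\Big)\,\#\,A_1\#\cdots\#A_r ,
\]
where $A_1,\dots,A_r$ are the remaining cores.

Both $\lambda_e$ and the circle $S^1\times\mathrm{pt}$ in the $e$-th summand can be taken to pass once through the $e$-th copy of $K^\tau$, and otherwise to stay in the complement of the weights. By (F2) and Lemma~\ref{lem:K}.(2), every loop in this complement is null-homotopic in $(\Omega^+)^\flat$. So the two circles are freely homotopic. By (F1) and Lemma~\ref{lem:surgery}, the twist of $\Omega^+$ along $\mathcal F$ is therefore
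\[
\Big(\mathop{\#}_{P_e\in\mathcal F}K^\tau\Big)\,\#\,A_1\#\cdots\#A_r .
\]

Finally, cap off all boundary components except the two which belong to the copy of $K^\tau$ coming from $P_*$. Every other copy of $K^\tau$ is capped with $N$ and $\overline C$, and becomes $D^\tau C$. A core $F_1$ or $\overline{F_1}$ is capped to give $DC$, and a core $F_2$ or $\overline{F_2}$ is capped to give $S^4$. The result is $K^\tau\#\Sigma$ with $\Sigma$ as claimed. Its two boundary components come from $G^v$ and $G^w$. So they are separated by the sphere, after the same $\Y$-moves as before.
\end{proof}

\begin{corollary}\label{cor:key}
If $X_a\sim X_b$ for some $a\neq b$, then the hypothesis of Proposition~\ref{prop:split} holds for a connected sum $\Sigma$ of copies of $DC$ and $D^\tau C$.
\end{corollary}

\begin{proof}
After possibly exchanging $a$ and $b$, we can find $m\geq2$ which divides $a$ but not $b$. Indeed, if one of them is zero, call it $a$ and take $m=b+1$. Otherwise arrange that $a>b$ and take $m=a$. Now apply Lemma~\ref{lem:invariance}, Lemma~\ref{lem:splits}, and Proposition~\ref{prop:local} with $V'=V(a,1)$.
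\end{proof}

\begin{proof}[Proof of Theorem~$\ref{th:main}$]
Take the manifolds $X_n$ of Definition~\ref{def:X}, and let $\Y$ be empty. It remains to show that no two of them are diffeomorphic. If two were, then Corollary~\ref{cor:key} would apply. Condition (a) would then contradict Proposition~\ref{prop:split}.(2), and condition (b) would contradict Proposition~\ref{prop:split}.(1).
\end{proof}

\section{Nonexistence of universal corks}\label{sec:universal}
To prove Theorem~\ref{th:universal}, we need a cork for which the conclusion of Proposition~\ref{prop:split}.(1) fails. We find one by using Heegaard Floer homology.

We work with $HF^-$ over $\mathbf F_2[[U]]$, graded so that the generator of $HF^-(S^3)$ has degree zero. The following properties are established in \cite{OS1}, \cite{OS2} and \cite{OS3}; see \cite{Ze} for the invariance of cobordism maps, and \cite{MO} for the completed coefficients.

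\begin{itemize}
\item For a rational homology sphere with a spin$^c$ structure, $HF^-$ is the sum of a finite torsion submodule and a free module of rank one. The degree of the free generator is the correction term $d$. The K\"unneth formula holds for connected sums, and $d$ is additive.\smallskip
\item A cobordism $W$ between such manifolds induces maps $F_{W,\s}$ of degree $(c_1(\s)^2-2\chi(W)-3\sigma(W))/4$, and these satisfy the composition law. After inverting $U$, the map $F_{W,\s}$ is an isomorphism if $b_1(W)=b_2^+(W)=0$, and it is zero if $b_2^+(W)>0$.\smallskip
\item The surgery exact triangle holds, each of its maps being a sum over the spin$^c$ structures on a $2$-handle cobordism.
\end{itemize}

If $A$ is a compact $4$-manifold bounded by a homology sphere, let $\psi(A,\s)\in HF^-(\partial A)$ be the image of the generator of $HF^-(S^3)$ under the map of the punctured $A$. We omit $\s$ when $A$ is contractible.

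\begin{lemma}\label{lem:floer}
Let $Q$ and $Q'$ be compact contractible $4$-manifolds with the same boundary.

$(1)$ $\psi(Q\#\Sigma)=\psi(Q)$ for every homotopy $4$-sphere $\Sigma$.

$(2)$ Suppose that $U^k$ annihilates the torsion submodule of $HF^-$ of every member of $\Y$. If $Q\sim Q'$, then $U^k(\psi(Q)-\psi(Q'))=0$.
\end{lemma}

\begin{proof}
For a contractible manifold, $\psi$ is a non-torsion element of degree zero. So the invariants of two contractible manifolds with the same boundary differ by a torsion element. Since $HF^-(S^3)$ has no torsion, the composition law gives $(1)$. It also shows that a $\Y$-move changes $\psi(Q)$ by the image of a torsion element of $HF^-$ of a member of $\Y$. This gives $(2)$.
\end{proof}

We use the following relative version of the cork theorem. The corks in it are the \emph{simple} ones of \cite{MS}; in particular they have no $3$-handles.

\begin{theorem}[Melvin--Schwartz {\cite[Theorem 1.16]{MS}}]\label{th:MS}
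Let $A\not\cong A'$ be compact simply connected $4$-manifolds with isomorphic intersection forms, bounded by the same homology sphere. Then $A'$ is obtained from $A$, relative to the boundary, by a twist along a cork $(C,\tau)$ with $\tau^2=\mathrm{id}$ and $DC\cong D^\tau C\cong S^4$.
\end{theorem}

\begin{proposition}\label{prop:order}
For every $k\geq0$ there is a cork $(C,\tau)$ as in Theorem~\ref{th:MS} with $U^k(\psi(C)-\psi(C^\tau))\neq0$.
\end{proposition}

\begin{proof}
Choose a knot $T\subset S^3$ such that both correction terms of $S^3_2(T)$ are at most $-2k-2$. By the surgery formula of \cite{NW}, the positive $(2,2r+1)$ torus knot has this property for large $r$. Choose $j\geq1$ such that $U^j$ annihilates the torsion submodule of $HF^-(S^3_1(T))$.

Let $\Pi$ be the connected sum of $j$ copies of the Poincar\'e sphere, oriented as the boundary of the negative definite $E_8$ plumbing. Then $HF^-(\Pi)$ is free on one generator $x$ of degree $2j$. Place $T$ in a ball in $\Pi$, and let $W$ be the cobordism from $\Pi$ to $\Pi\#S^3_1(T)$ given by a $(+1)$-framed $2$-handle along $T$. Since $b_2^+(W)=1$, every $F_{W,\s}(x)$ is torsion. The K\"unneth formula thus gives
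\begin{equation}\label{eq:kill}
U^jF_{W,\s}(x)=0\quad\text{for all }\s.
\end{equation}

Now consider the exact sequence
\[
HF^-(\Pi\#S^3_2(T))\xrightarrow{\ G\ } HF^-(\Pi)\xrightarrow{\ \sum_\s F_{W,\s}\ } HF^-(\Pi\#S^3_1(T)).
\]
The map $G$ kills torsion elements, as its target is free. It comes from a negative definite cobordism with $b_2=1$, so each of its summands raises degree by at most $1/4$. The free generators of its domain have degree at most $2j-2k-2$. Therefore $U^kx$ is not in the image of $G$, and
\begin{equation}\label{eq:survive}
U^kF_{W,\s_1}(x)\neq0\quad\text{for some }\s_1.
\end{equation}

The manifold $\Pi$ has the following two simply connected negative definite fillings with $b_2=8j$. Let $B$ be the boundary sum of $j$ copies of the $E_8$ plumbing. Let $B'$ be the boundary sum of $j$ copies of the $(-1)$-framed trace of the left-handed trefoil, blown up $7j$ times. For the spin structure $\s_0$ on $B$, the element $\psi(B,\s_0)$ is nonzero of degree $2j$, so it equals $x$. The intersection form of $B'$ is diagonal, so every $\psi(B',\s)$ has degree at most zero and is a multiple of $U^jx$.

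Put $A=B\cup W$ and $A'=B'\cup W$. By \eqref{eq:kill}, all the invariants $\psi(A',\s)$ vanish. By \eqref{eq:survive}, we have $U^k\psi(A,\s_2)\neq0$ for $\s_2=\s_0\cup\s_1$. Both manifolds are simply connected. Their intersection forms are odd and indefinite with the same rank and signature, so they are isomorphic. Theorem~\ref{th:MS} gives a cork $(C,\tau)$ in $A$ whose twist is $A'$. By the composition law, the cobordism $A-\Int C$ with the spin$^c$ structure $\s_2$ maps $\psi(C)$ to $\psi(A,\s_2)$, and it maps $\psi(C^\tau)$ to zero. The claim follows.
\end{proof}

\begin{proof}[Proof of Theorem~$\ref{th:universal}$]
Since $\Y$ is finite, we can choose $k$ as in Lemma~\ref{lem:floer}.(2). Let $(C,\tau)$ be given by Proposition~\ref{prop:order}, and let $X_n$ be the manifolds of Definition~\ref{def:X} for this cork. Property $(1)$ holds by construction.

Suppose that $X_a\sim X_b$ for some $a\neq b$. Corollary~\ref{cor:key} and Proposition~\ref{prop:split}.(1) give $C^\tau\#\Sigma'\sim C\#\Sigma''$ for some homotopy spheres $\Sigma'$ and $\Sigma''$. Then $U^k(\psi(C)-\psi(C^\tau))=0$ by Lemma~\ref{lem:floer}, a contradiction. So no two of the $X_n$ are related by $\Y$-moves, and in particular $(2)$ holds.
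\end{proof}

\section{Further remarks}\label{sec:remarks}
The proof of Theorem~\ref{th:universal} excludes all $\Y$-moves. So the corks in its property $(2)$ may have $3$-handles and arbitrary boundary diffeomorphisms. In Theorem~\ref{th:main}, the absence of $3$-handles is used only for Lemma~\ref{lem:K}.

Homotopy spheres cannot simply be ignored in Theorem~\ref{th:main}. Suppose that a cork satisfies $C^\tau\cong C\#\Sigma$ for an exotic $4$-sphere $\Sigma$. Then the twist of a $4$-manifold $X$ along any copy of $C$ is $X\#\Sigma$, so at most one new smooth structure appears. A version of the theorem with no proviso would therefore have to rule out such corks.

We do not know whether Theorems~\ref{th:main} and~\ref{th:universal} hold with simply connected $X_n$. Our argument needs a covering space with many ends in order to confine a $3$-sphere, so these questions will require a different method.

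\end{document}
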